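\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.54cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Massive Löwner Chains with Singular Drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60J67, 60H10, 30C35}
\keywords{Löwner equation, massive SLE, domain Markov property, conformal covariance, singular drift}

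\begin{abstract}
For every $\kappa\in(0,8)$ we construct a massive version of $SLE_\kappa$ whose
driving function has a local drift of the form $m(\gamma)\,|d\gamma|^{p}|dt|^{1/2}$,
where $p=(16+\kappa-\sqrt{\kappa^2+64})/16$. No other exponent gives a local, monotone,
conformally covariant drift. The equation has a unique global strong solution, and the
resulting curves are conformally covariant and have the domain Markov property. They
have the same phases and the same dimension as $SLE_\kappa$. Their laws, however, are
singular with respect to $SLE_\kappa$, even when the curves are simple.
\end{abstract}

\maketitle

\section{Introduction}

Löwner's equation \cite{Loewner} encodes a growing slit by a real driving function.
Schramm \cite{Schramm} observed that a random curve with \emph{conformal invariance} and
the \emph{domain Markov property} must be driven by $\sqrt\kappa B_t$, where $B$ is a
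Brownian motion. The resulting curves, $SLE_\kappa$, describe interfaces of critical
lattice models.

Ivanov, Tochin and Vasil'ev \cite{ITV} asked which other stochastic equations generate
random curves with such properties, and how close these curves are to $SLE$. They
introduced slit holomorphic stochastic flows and showed that all of them are locally
absolutely continuous with respect to $SLE_\kappa$ \cite[Section 7.2]{ITV}.

The same questions arise for lattice models away from criticality. Their interfaces keep
the domain Markov property, but are only conformally \emph{covariant}: the law depends on
a function $m$, the \emph{mass}, which transforms as a density. A theory of such
\emph{massive $SLEs$} was proposed in \cite{BBK, MS} and has been developed one model at
a time. For the loop-erased walk \cite{MS, CW}, the harmonic explorer \cite{MS, Papon}
and the Ising model \cite{Feng}, where $\kappa\le4$, the massive curves are again
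absolutely continuous with respect to $SLE_\kappa$. Near-critical percolation interfaces,
on the other hand, are singular with respect to $SLE_6$ \cite{NW}. Garban, Pete and
Schramm \cite[Section 13.3]{GPS} predicted for them the drift
$\mathrm{const}\cdot|d\gamma|^{3/4}|dt|^{1/2}$, and pointed out that it is already
difficult to give a meaning to such an equation.

In view of these examples, Makarov and Smirnov \cite[Section 4]{MS} posed the following
questions. Can massive driving diffusions be found for the other values of $\kappa$, and
do they define random curves? Do these curves have the exponents of $SLE_\kappa$? Is every
perturbation absolutely continuous when $\kappa\le4$, so that singularity is caused by
double points?

We study these questions in the continuum, for Markovian and conformally covariant
perturbations. Throughout the paper $0<\kappa<8$ and
\begin{equation}\label{eq:constants}
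 \varpi=\sqrt{\kappa^2+64}-\kappa\in(0,8),\qquad p=1-\frac{\varpi}{16},\qquad
 \mu=\frac{8+\varpi}{2\kappa}.
\end{equation}
We construct a massive $SLE_\kappa$ for each such $\kappa$, show that it has the
dimension of $SLE_\kappa$, and answer the last question in the negative.

The text is arranged as follows.

Section~\ref{sec:prelim} fixes the notation. In Section~\ref{sec:admissible} we
estimate Löwner chains driven by a Brownian motion with a singular drift.

In Section~\ref{sec:drift} we show that the centered inverse maps $f_t$ of such a chain
define a continuous increasing process
\[
 A_t=\lim_{y\to0}\ \frac2y\int_0^t\!\!\int_\R
 \frac{\bigl(y\,|f_s'(xy+iy)|\bigr)^p}{(1+x^2)^{1+\mu/2}}\,dx\,ds .
\]
The quantity $y|f_s'(iy)|$ measures the displacement of the trace $\gamma$ in time $y^2$,
so $dA$ is a rigorous version of $|d\gamma|^p|dt|^{1/2}$.

Section~\ref{sec:equation} contains the main result, Theorem~\ref{th:main}: the
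\emph{massive Löwner equation}
\begin{equation}\label{eq:main}
 \frac{\partial}{\partial t}g_t(z)=\frac{2}{g_t(z)-W_t},\qquad
 dW_t=\sqrt\kappa\,dB_t+m(\gamma_t)\,dA_t,
\end{equation}
has a unique strong solution for all times. Here both $\gamma$ and $A$ are functionals of
the unknown $W$. Conformal covariance and the domain Markov property follow
(Theorem~\ref{th:markov}).

In Section~\ref{sec:geometry} we prove that the curve is simple exactly when
$\kappa\le4$ and has dimension $1+\kappa/8$, and that the measure $dA$ has dimension
\begin{equation}\label{eq:dA}
 d_A=1-\frac{\varpi}{32}\Bigl(1-\frac{\varpi}{8}\Bigr)^2<1
\end{equation}
(Theorem~\ref{th:geometry}). As a consequence, the law of the curve is singular with
respect to $SLE_\kappa$ for every $\kappa\in(0,8)$ (Theorem~\ref{th:singular}). In
particular, these curves are not obtained from the flows of \cite{ITV}, even locally.

In Section~\ref{sec:rigidity} we show that \eqref{eq:main} involves no arbitrary choice.
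Up to a constant, $A$ is the only local, increasing, conformally covariant functional of
$SLE_\kappa$ that scales like a drift (Theorem~\ref{th:rigidity}).

For $\kappa=6$ we get $p=3/4$, as predicted in \cite{GPS}, and for $\kappa=4$ we get
$p=(5-\sqrt5)/4$. We make no claim about convergence of lattice models to these curves,
and the range $\kappa\ge8$ is not covered.

Several of our tools are borrowed. The local martingales \eqref{eq:M} come from
\cite{RS, SW}. Running the forward flow from a grid of points, as in
Lemma~\ref{lem:tip}, is the method of \cite{MSY, Yuan}. The construction of $A$ from a
potential, and its characterization, follow the ideas of Lawler and Sheffield \cite{LS}
for the natural parametrization. Restricting second moments to points with typical
behavior is familiar from \cite{JVL}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Löwner chains in a marked domain}
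We need a class of initial domains which is preserved by the evolution. Call a univalent
map $F:\HH\to\HH$ \emph{regular} if $F(w)-w$ is bounded and $y|F'(iy)|=O(y^{\beta_0})$ as
$y\to0$, for some $\beta_0>0$. The main example is $F=\id$.

Let $F$ be regular, and let $g_t$ be the chordal Löwner chain driven by a continuous
function $W$ with $W_0=0$. Put
\[
 f_t(w)=F\bigl(g_t^{-1}(w+W_t)\bigr),\qquad \Omega_t=f_t(\HH),\qquad
 r_t(w)=|f_t'(w)|\im w .
\]
For $z\in\Omega_0$, let $T(z)$ be the time at which $z$ leaves $\Omega_t$. For $t<T(z)$ put
\[
 Z_t=X_t+iY_t=f_t^{-1}(z),\qquad S_t=Y_t/|Z_t|,\qquad \Upsilon_t=r_t(Z_t).
\]
Then
\begin{equation}\label{eq:flow}
 dZ=\frac2Z\,dt-dW,\qquad \frac{dY}{Y}=-\frac{2\,dt}{|Z|^2},\qquad
 \frac{d\Upsilon}{\Upsilon}=-\frac{4S^2dt}{|Z|^2}.
\end{equation}
We write $\sigma_y=\sigma_y(z)$ for the time at which $Y_t=y$, and say that $z$ is
\emph{captured} at that time.

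As long as $t$ and $W$ stay bounded, so does $f_t(w)-w$. The Schwarz lemma gives
$\Upsilon_t\le\im z$. By Koebe's theorems, $\Upsilon_t$ is within a factor $2$ of
$\dist(z,\partial\Omega_t)$, we have $|f_t''(w)/f_t'(w)|\le3/\im w$, and
\begin{equation}\label{eq:koebe}
 \max\Bigl\{\frac{r_t(w)}{r_t(i\rho)},\ \frac{r_t(i\rho)}{r_t(w)},\
 \frac{|f_t(w)-f_t(i\rho)|}{r_t(i\rho)}\Bigr\}
 \le\Bigl(\frac{|w|^2+\rho^2}{\rho\im w}\Bigr)^2 .
\end{equation}
Moreover,
\begin{equation}\label{eq:grid}
 |z-f_t(w)|\le\tfrac18r_t(w)\quad\Longrightarrow\quad
 |Z_t(z)-w|\le\tfrac12\im w,\quad \Upsilon_t(z)\asymp r_t(w).
\end{equation}

\subsection{Driving processes}
From now on $W=\sqrt\kappa B+\delta$. Here $B$ is a Brownian motion in a filtration
$(\F_t)$ satisfying the usual conditions, and $\delta$ is a continuous adapted process of
locally finite variation with $\delta_0=0$. The variation of $\delta$ on $[0,t]$ is
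denoted by $D_t$. To \emph{freeze} $\delta$ at a stopping time $\tau$ means to replace it
by $\delta_{\cdot\wedge\tau}$.

\begin{definition}
The process $W$ is \emph{admissible} if $D$ is almost surely locally Hölder continuous
with a nonrandom exponent $\alpha>1/2$. It belongs to the class $\cA(\alpha,K)$ if
$D_\infty\le K$ and $D_t-D_s\le K(t-s)^\alpha$ for all $s<t$.
\end{definition}

By freezing, almost sure statements about admissible processes reduce to the classes
$\cA(\alpha,K)$. If $W$ is admissible and $u$ is a finite stopping time, then
$W^u=W_{u+\cdot}-W_u$ is admissible.

\subsection{One-point observables}
For $\nu\in\R$ put
\[
 M^\nu_t=\Upsilon_t^{-a(\nu)}Y_t^{b(\nu)}S_t^{\nu},\qquad
 a(\nu)=\frac{\nu(\kappa\nu+2\kappa-8)}8,\qquad b(\nu)=\frac{\nu(\kappa\nu+\kappa-8)}4 .
\]
All processes attached to $z$ are set to $0$ at times $t\ge T(z)$, including $t=\infty$.
By Itô's formula,
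\begin{equation}\label{eq:M}
 dM^\nu=\nu M^\nu X|Z|^{-2}\,dW .
\end{equation}
Two values of $\nu$ are special. For $\nu_0=8/\kappa-1$ we have $b(\nu_0)=0$ and
$a(\nu_0)=2-d$, where $d=1+\kappa/8$. For $\mu$ from \eqref{eq:constants} we have
$b(\mu)=1$ and $a(\mu)=2-p$, and we write $M=M^\mu$. Since $\kappa<8$,
\begin{equation}\label{eq:ineq}
 \mu>\tfrac12,\qquad 2\mu+p>\tfrac14\kappa\mu+p=2+\tfrac1{16}\varpi>2 .
\end{equation}
In the coordinate $w=Z_t(z)=\varrho e^{i\theta}$, with $dz$ denoting area,
\begin{equation}\label{eq:polar}
 M_t\,dz=r_t(w)^p\sin^{\mu-1}\theta\,d\theta\,d\varrho,\qquad
 dz=\Bigl(\frac{r_t(w)}{\sin\theta}\Bigr)^2\frac{d\theta\,d\varrho}{\varrho}.
\end{equation}

\section{Admissible Löwner chains}\label{sec:admissible}

\subsection{Steps and test processes}
Girsanov's theorem does not apply to a singular drift, so we compare the drift with the
noise on each scale separately. Let $u$ be a stopping time and let $\rho>0$ be
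$\F_u$-measurable. The \emph{$\rho$-step} from $u$ lasts until one of $\sqrt{t-u}$,
$|B_t-B_u|$ and $D_t-D_u$ reaches $\rho/10$. Increments over a step are denoted by
$\Delta$. If $|Z_u|\ge\rho$, then by \eqref{eq:flow} each of $|Z|$, $Y$ and $\Upsilon$
changes by a factor of at most $2$ during the step. A \emph{step of $z$} is a step with
$\rho=|Z_u(z)|$.

A positive process $N$ on $[0,T(z))$ is a \emph{test process} with constant $C_1$ if
\[
 dN=N\bigl(\xi\,dB+\xi'\,d\delta-\zeta|Z|^{-2}dt\bigr),\qquad
 |\xi|,|\xi'|\le C_1/|Z|,\qquad 0<\zeta\le C_1,
\]
and $N$ and $\zeta$ change by a factor of at most $C_1$ during each step of $z$.

\begin{lemma}\label{lem:step}
There is $\eta=\eta(C_1)>0$ with the following property. Let $u$ be a stopping time, and
let $\rho_0\le\infty$ be $\F_u$-measurable, with $D_\infty-D_u\le K\rho_0$. Suppose that
\begin{equation}\label{eq:small}
 \E[\Delta D\,|\,\F_v]\le\eta\,\zeta_v|Z_v|
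\end{equation}
for each step of $z$ from a stopping time $v\ge u$ with $|Z_v|<\rho_0$. Then
$\E[N_\sigma|\F_u]\le C(C_1,K)N_u$ for all stopping times $\sigma\ge u$.
\end{lemma}

\begin{proof}
Consecutive steps of $z$ exhaust $[u,T(z))$. Let $V$ be the integral of $dD/|Z|$ over
those steps which start with $|Z|\ge\rho_0$. Then $V\le2K$, and $Ne^{-C_1V}$ is a
supermartingale during such steps.

Consider any other step, from $v$, and put $\rho=|Z_v|$. If $\eta$ is small, then by
\eqref{eq:small} this step is ended by $D$ with conditional probability at most $1/2$.
Hence $2\E[\Delta t|\F_v]=\E[\Delta t+(\Delta B)^2|\F_v]\ge\rho^2/200$, and
\[
 \E[\Delta N|\F_v]\le N_v\bigl(C\rho^{-1}\E[\Delta D|\F_v]
 -c\,\zeta_v\rho^{-2}\E[\Delta t|\F_v]\bigr)\le N_v\zeta_v(C\eta-c')\le0 .
\]
So $Ne^{-C_1V}$ is a supermartingale along the ends of the steps. We stop it at the end
of the step containing $\sigma$, where $N\ge N_\sigma/C_1$.
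\end{proof}

We shall use the following test processes. For any $\nu\in\R$ and $\eps>0$,
\begin{equation}\label{eq:T1}
 N=M^\nu Y^\eps\qquad\text{has}\qquad\zeta=2\eps .
\end{equation}
Next, let $\nu\in\{\mu,\nu_0\}$ and $0<k<2\nu+1-8/\kappa$. This allows all $k<1$ if
$\nu=\mu$, and all $k<\nu_0$ if $\nu=\nu_0$. When $d(M^\nu S^{-k})$ is written in terms of
$dW$ and $dt$, the coefficient of $M^\nu|Z|^{-2}dt$ is
\[
 kS^{-k}\Bigl[\frac\kappa2S^2-\frac\kappa2\Bigl(2\nu+1-\frac8\kappa-k\Bigr)(1-S^2)\Bigr]
 \le-cS^{-k}+CS^2 .
\]
Let $G$ be either $Y$ or $\Upsilon$. By \eqref{eq:flow}, $G^\eps$ decreases at relative
rate at least $2\eps S^2|Z|^{-2}$. Therefore, if $Q=G^\eps(S^{-k}+C_0)$ with $C_0$ large,
\begin{equation}\label{eq:T2}
 M^\nu Q\ \text{ has }\ \zeta\asymp1,\qquad
 M^\nu(1+\lambda Q)\ \text{ has }\ \zeta\asymp\min(1,\lambda G^\eps S^{-k}).
\end{equation}
These are test processes with constants independent of $\lambda>0$.

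\begin{corollary}\label{cor:moments}
Let $W\in\cA(\alpha,K)$, and let $u\le\sigma$ be stopping times. Then
$\E[N_\sigma|\F_u]\le CN_u$ for $N=M^\nu Y^\eps$ and for $N=M^\nu Q$. If
$\nu\in\{\mu,\nu_0\}$ and $k$ is small, then
\begin{equation}\label{eq:amp}
 \E[M^\nu_\sigma|\F_u]\le C(1+|Z_u|^k)M^\nu_u .
\end{equation}
Also $\E M^\nu_{\sigma_y}\ge cM_0^\nu$ for $y<Y_0$ and $z$ in a bounded set. The constants
depend on $W$ only through $\alpha$ and $K$.
\end{corollary}

\begin{proof}
In a $\rho$-step $\Delta D\le K\rho^{2\alpha}$. So \eqref{eq:small} holds below some
nonrandom $\rho_0$ whenever $\zeta\ge c\min(1,|Z|^k)$ with $k<2\alpha-1$. This gives the
first statement. For \eqref{eq:amp} use $M^\nu(1+Q)$ with $G=Y$ and $\eps=k$, for which
$Q\asymp|Z|^k$.

The time $\sigma_y$ is finite, by \eqref{eq:flow} and because $|Z_t|^2=O(t\log\log t)$.
Put $U=\int\nu X|Z|^{-2}d\delta$. Up to $\sigma_y$ the process $M^\nu e^{-U}$ is a bounded
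martingale, and $M^\nu e^{-2U}(1+Q)$ is a test process. By the Cauchy--Schwarz inequality,
\[
 (M_0^\nu)^2\le\E M^\nu_{\sigma_y}\cdot\E\bigl[(M^\nu e^{-2U})_{\sigma_y}\bigr]
 \le CM_0^\nu\,\E M^\nu_{\sigma_y}.\qedhere
\]
\end{proof}

\subsection{The trace}
For $\beta>0$ put $\Xi_t=\sup\{y^{-\beta}r_s(iy):s\le t,\ y\le1\}$.

\begin{lemma}\label{lem:tip}
There are $\beta\in(0,\beta_0]$ and a test process $N^\circ$ of the form \eqref{eq:T1},
both depending only on $\kappa$ and $F$, with the following property. Suppose that
$\E N^\circ_\sigma\le C_2N^\circ_0$ for all $z$ and all stopping times $\sigma$. Let
$\tau$ be the first time at which $t+|W_t|=K$. Then $\PP(\Xi_\tau>x)\to0$ as $x\to\infty$,
at a rate depending only on $C_2,K,\kappa$ and $F$.
\end{lemma}

\begin{proof}
Take $\nu=\nu_0/2$, so that $b(\nu)<0$. Let $N^\circ=\Upsilon^{-a(\nu)}Y^{-c_0}S^\nu$,
where $0<c_0<|b(\nu)|$ and $c_0+2c_0/\beta_0\le\nu$. On bounded sets
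$\Upsilon_0\le C|Z_0|^{\beta_0}S_0^{-2}$ by \eqref{eq:koebe}. It follows that
$N_0^\circ\le C\Upsilon_0^{-C'}$ there.

Let $h\le1$, and suppose that $r_t(iy)\ge h$ for some $t\le\tau$. The point $f_t(iy)$
lies in a fixed bounded set. By \eqref{eq:grid}, one of $O(h^{-2})$ points $z$ of a grid
of mesh $h/8$ satisfies $|Z_t-iy|\le y/2$ and $ch\le\Upsilon_t\le C$. For this point
$N_0^\circ\le Ch^{-C'}$ and $N^\circ_t\ge ch^{|a(\nu)|}y^{-c_0}$. Thus our event has
probability at most $Ch^{-C''}y^{c_0}$. Take $h=y^\beta$ with $\beta<c_0/C''$, sum over
dyadic $y$, and use \eqref{eq:koebe}.
\end{proof}

By Corollary~\ref{cor:moments}, $\Xi_t<\infty$ for every admissible $W$. Hence
$\gamma_t=\lim_{y\to0}f_t(iy)$ exists locally uniformly in $t$, and every $f_t$ is
regular. If $F=\id$, the chain is generated by the curve $\gamma$
\cite[Theorem 4.1]{RS}. For general $F$, the part of $\gamma$ inside $\Omega_0$ is the
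image of that curve under $F$.

\subsection{Typical points}
For $\nu\in\{\mu,\nu_0\}$ let $q=q(\nu)=b'(\nu)/a'(\nu)>0$. A computation gives
$q(\mu)=1+\varpi^2/64$, so that $1+p\,q(\mu)=2d_A$. Given a small $\eps$ and a large $L$,
we call $z$ \emph{good at time $t$} if throughout $[0,t]$
\[
 S\ge Y^\eps/L,\qquad Y^{q+\eps}/L\le\Upsilon\le LY^{q-\eps}.
\]

\begin{lemma}\label{lem:good}
As $L\to\infty$, $\E[M^\nu_{\sigma_y};\ z\text{ is not good at }\sigma_y]\to0$, uniformly
in $y$, in $W\in\cA(\alpha,K)$ and in $z$ from a compact subset of $\Omega_0$.
\end{lemma}

\begin{proof}
Fix a small $k$ and take $h\ll\eps$. Consider the three test processes
$M^\nu Y^{kh}(S^{-k}+C_0)$ and $M^{\nu\pm h}Y^{h^2}$. Let $\tau$ be the first time at which
one of them reaches $\Lambda M^\nu$. Then $\E M^\nu_\tau\le C/\Lambda$ by
Corollary~\ref{cor:moments}.

Up to $\tau$ the first process gives $S\ge\Lambda^{-1/k}Y^h$, and hence
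$|Z|\le C\Lambda^{1/k}$. Using \eqref{eq:amp} with the exponent $k/2$, we get
$\E[M^\nu_{\sigma_y};\tau\le\sigma_y]\le C\Lambda^{-1/2}$. The other two processes give
$cY^{q+O(h)}\le\Upsilon\le CY^{q-O(h)}$ up to $\tau$, with constants depending on
$\Lambda$. So $z$ is good up to $\tau$ if $L=L(\Lambda)$ is large.
\end{proof}

Two properties of good points will be needed.
\begin{itemize}
\item[(G1)] While $z$ is good, $dY/dt\le-cY^{2\eps-1}$. So $z$ stays good for time at most
$Ch^{2-2\eps}$ after $Y$ has reached the level $h$.
\item[(G2)] At any time, the images $Z_t(z)$ of the good points with $h\le Y_t\le2h$ are
covered by $Ch^{-\eps}$ squares of side $h$ at height $h$. By Koebe's theorem, $f_t$ has
bounded distortion on each of these squares.
\end{itemize}

\section{The drift}\label{sec:drift}

For a bounded continuous function $\varphi$ on $\overline\HH$ and $y>0$, put
\begin{equation}\label{eq:v}
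 v^y_t[\varphi]=\int_\R\varphi(f_t(w))\,r_t(w)^p\,\frac{2y^\mu}{|w|^{2+\mu}}\,dx,
 \quad w=x+iy,\qquad A^y_t[\varphi]=\int_0^tv^y_s[\varphi]\,ds .
\end{equation}
We write $A^y=A^y[1]$. Points $z=f_t(w)$ outside a large disk contribute $O(y^\mu)$, so
we may always assume that $\varphi$ has compact support. The map $(s,x)\mapsto f_s(x+iy)$
is injective and has Jacobian $2y|f_s'(w)|^2/|w|^2$, by \eqref{eq:flow}. Hence $A^y$ is the
total weight of the captured points:
\begin{equation}\label{eq:capture}
 A^y_t[\varphi]=\int\varphi(z)\,M_{\sigma_y}(z)\,\one\{0<\sigma_y\le t\}\,dz .
\end{equation}
We integrate \eqref{eq:M} up to $t\wedge\sigma_y$, and then in $z$. All integrands are
bounded, so the stochastic Fubini theorem gives
\begin{equation}\label{eq:identity}
 A^y_t[\varphi]=\int_{Y_0>y}\varphi M_0\,dz-\int_{Y_t>y}\varphi M_t\,dz
 +\int_0^t\Bigl(\int_{Y_s>y}\mu\varphi M_s\frac{X_s}{|Z_s|^2}\,dz\Bigr)dW_s .
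\end{equation}

\begin{lemma}\label{lem:potential}
There is $\beta_1\in(0,1)$, depending only on $\kappa$ and $F$, such that
\begin{equation}\label{eq:star}
 \int_{|z|<R}M_t\,Y_t^{-1-\beta_1}\,dz\le C(K,R)
\end{equation}
whenever $t$, $\sup_{s\le t}|W_s|$ and $\Xi_t$ are at most $K$.
\end{lemma}

\begin{proof}
By \eqref{eq:polar}, the integral is that of
$r_t^p\varrho^{-\beta_1}\sin^{\mu-2-\beta_1}\theta$ with respect to
$d\theta\,d\varrho/\varrho$, and $\varrho$ is bounded. By \eqref{eq:koebe},
$r_t^\eps\le C\varrho^{\beta\eps}\sin^{-2\eps}\theta$. So the integrand is at most
\[
 C\,(r_t/\sin\theta)^{p-\eps}\cdot\varrho^{\beta\eps-\beta_1}
 (\sin\theta)^{\mu+p-2-\beta_1-3\eps}.
\]
The power $2/(p-\eps)$ of the first factor has integral at most $\pi R^2$, by
\eqref{eq:polar}. The conjugate power $2/(2-p+\eps)$ of the second factor is integrable if
$\eps$ is small and $\beta_1<\beta\eps$ is small, because $2\mu+p>2$. It remains to apply
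Hölder's inequality.
\end{proof}

Under the assumptions of the lemma, \eqref{eq:identity} shows that for $y<h$
\begin{equation}\label{eq:levels}
 A^y_t[\varphi]-A^h_t[\varphi]=P_0-P_t+\int_0^tH_s\,dW_s,\qquad
 |P|\le Ch^{1+\beta_1},\quad|H|\le Ch^{\beta_1}.
\end{equation}
Also, by Koebe's theorem $|v^y_t[\varphi]|$ is at most a constant times the integral of
$M_t|Z_t|^{-2}$ over a bounded part of $\{y\le Y_t\le2y\}$. Therefore
\begin{equation}\label{eq:vbound}
 |v^y_t[\varphi]|\le Cy^{\beta_1-1}.
\end{equation}

\begin{proposition}\label{prop:A}
Let $W$ be admissible. There is a continuous nondecreasing adapted process $A$ such that
$A^y_t[\varphi]\to\int_0^t\varphi(\gamma_s)\,dA_s$ as $y\to0$, in probability and locally
uniformly in $t$. The measure $dA$ does not charge $\{t:\gamma_t\in\partial\Omega_0\}$.
\end{proposition}

\begin{proof}
The limits exist by \eqref{eq:levels}. Let $A$ be the limit of $A^y$. To identify the
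others, assume $W\in\cA(\alpha,K)$ and use \eqref{eq:capture}. By \eqref{eq:amp}, points
outside a large compact subset of $\Omega_0$ carry a small expected weight, uniformly in
$y$. By Lemma~\ref{lem:good}, the same is true of points which are not good when captured.
If $z$ is good and is captured at time $s$, then \eqref{eq:koebe} with $\rho=|Z_s|$ gives
$|z-\gamma_s|\le C\Xi_s\,y^{\beta(1-\eps)-2\eps}$. This tends to $0$ for small $\eps$, and
both assertions follow.
\end{proof}

\section{The massive Löwner equation}\label{sec:equation}

\begin{theorem}\label{th:main}
Let $0<\kappa<8$, let $F$ be regular, and let $m$ be a real Lipschitz function on
$\overline\HH$ with compact support. Then the equation
\begin{equation}\label{eq:sde}
 W_t=\sqrt\kappa\,B_t+\int_0^tm(\gamma_s)\,dA_s,\qquad t\ge0,
\end{equation}
has an admissible solution adapted to the filtration of $B$. Any two admissible solutions
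with the same $B$ coincide almost surely.
\end{theorem}

No smallness of $m$ is required. We prove uniqueness first, since the existence proof
uses it.

\subsection{Pathwise uniqueness}

\begin{lemma}\label{lem:stability}
Let $W$ and $\tilde W$ be driving functions such that $W-\tilde W$ has finite variation
$J_u$ on $[0,u]$. Let $z=f_t(w)$ and $e=\int_0^tdJ_u/Y_u(z)$. Then
\[
 \bigl|\log(\tilde r_t(w)/r_t(w))\bigr|\le3e,\qquad|\tilde f_t(w)-f_t(w)|\le Ce,
\]
where $C$ depends only on $F$ and on upper bounds for $t$ and $\im w$.
\end{lemma}

\begin{proof}
Put $\Psi_u(z)=\tilde f_u(Z_u(z))$, so that $\Psi_0(z)=z$, $\Psi_t(z)=\tilde f_t(w)$ and
$\Psi_t'(z)=\tilde f_t'(w)/f_t'(w)$. When $\Psi_u$ is differentiated in $u$, the terms
coming from the two Löwner equations cancel. We obtain
\[
 d\Psi_u=\tilde f_u'(Z_u)\,d(\tilde W-W)_u,\qquad
 d\log\Psi_u'=\frac{\tilde f_u''}{\tilde f_u'}(Z_u)\,d(\tilde W-W)_u .
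\]
Finally, $|\tilde f_u''/\tilde f_u'|\le3/Y_u$ and
$|\tilde f_u'|\le\im\tilde f_u/Y_u\le C/Y_u$ at the point $Z_u$.
\end{proof}

\begin{proof}[Proof of uniqueness in Theorem~\ref{th:main}]
Let $W$ and $\tilde W$ be two solutions. Let $\tau$ be the first time at which, for either
of them, one of the following exceeds $K$: $t+|W_t|$, $\Xi_t$, the $\alpha$-Hölder
constant of $D$, or the $\frac13$-Hölder constant of $W$. We freeze both drifts at $\tau$.
It suffices to show that the variation $J$ of $W-\tilde W$ vanishes.

Let $e$ be as in Lemma~\ref{lem:stability}, and define $\tilde e$ by exchanging the two
chains. The lemma holds with $\min(e,\tilde e)$ in place of $e$. Hence for $t\le\tau$
\[
 |m(f_t)r_t^p-m(\tilde f_t)\tilde r_t^p|
 \le C\bigl(r_t^p\,e\,\one\{|f_t|<R\}+\tilde r_t^p\,\tilde e\,\one\{|\tilde f_t|<R\}\bigr)
\]
for a fixed $R$. Variation is lower semicontinuous, so for $\lambda\ge1$
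Proposition~\ref{prop:A} and the change of variables \eqref{eq:capture} give
\begin{equation}\label{eq:gronwall}
 \E\int_0^\tau e^{-\lambda t}dJ_t
 \le\limsup_{y\to0}\E\int_0^\tau e^{-\lambda t}\bigl|v^y_t[m]-\tilde v^y_t[m]\bigr|\,dt
 \le C\limsup_{y\to0}\,(I_y+\tilde I_y),
\end{equation}
where
\[
 I_y=\E\int_{|z|<R}e^{-\lambda\sigma_y}M_{\sigma_y}\one\{\sigma_y\le\tau\}
 \int_0^{\sigma_y}\frac{dJ_u}{Y_u}\,dz
\]
and $\tilde I_y$ is the same expression for $\tilde W$.

Let $u<\sigma_y\le\tau$. By \eqref{eq:flow} and the Hölder bound on $W$, the quantities
$|Z|$ and $Y$ change by a factor of at most $2$ within time $c|Z_u|^3$ after $u$. So either
$Y_u\le2y$ or $\sigma_y\ge u+c|Z_u|^3$. We now replace $M_{\sigma_y}$ by its optional
projection at time $u$, which is at most $CM_u$ by \eqref{eq:amp}. This gives
\[
 I_y\le C\,\E\int_0^\tau e^{-\lambda u}\int_{|z|<R}\frac{M_u}{Y_u}
 \Bigl(e^{-c\lambda|Z_u|^3}+\one\{Y_u\le2y\}\Bigr)dz\,dJ_u .
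\]
By \eqref{eq:star}, the inner integral is at most $C(\lambda^{-\beta_1/3}+y^{\beta_1})$.
Thus the left-hand side of \eqref{eq:gronwall}, which is finite, is at most
$C\lambda^{-\beta_1/3}$ times itself. Taking $\lambda$ large, we get $J_\tau=0$.
\end{proof}

\subsection{Existence}
The difficulty here is that the drift acts on the maps which define it, so that it might
explode. We exclude this by an induction on scales.

\begin{proof}[Proof of existence in Theorem~\ref{th:main}]
Let $m$ be supported in $\{|z|\le R\}$. Fix a Lipschitz function $\psi$ with
$0\le\psi\le1$ which equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Fix also
$\eps_0\le1/16$, to be chosen below independently of $y\in(0,1]$. Consider the regularized
equation
\begin{equation}\label{eq:regularized}
 \frac{d\delta_t}{dt}=\int_\R m(f_t(w))\,\psi\Bigl(\frac{r_t(w)}{\eps_0}\Bigr)
 r_t(w)^p\frac{2y^\mu}{|w|^{2+\mu}}\,dx,\qquad w=x+iy .
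\end{equation}
The right-hand side is bounded. By Lemma~\ref{lem:stability}, in which $e\le J_t/y$, it is
Lipschitz in $\delta$ for the variation norm. Picard iteration therefore gives an
admissible solution $W^{(y)}$ adapted to $B$. We estimate it uniformly in $y$, in three
claims.

First we divide time into \emph{periods} $[u_j,u_{j+1})$. Put $u_0=0$ and
\[
 E_j=\{z\in\Omega_{u_j}:|z|\le R,\ \dist(z,\partial\Omega_{u_j})\ge8\eps_0\}.
\]
Let $u_{j+1}$ be the first time after $u_j$ at which $\dist(\gamma_t,E_j)\le2\eps_0$. The
points of the sets $E_j$ which end the periods are $6\eps_0$-separated. So the number of
periods is at most a nonrandom $n_0=n_0(R,\eps_0)$. During the $j$th period, the points of
$E_j\cap\Omega_t$ have $\Upsilon\ge\eps_0$ and do not contribute to
\eqref{eq:regularized}. All the points which do contribute have $\Upsilon\le16\eps_0$ from
time $u_j$ on.

\medskip
\textbf{Claim 1.} Let $\delta$ be frozen at $u_{j+1}$. There is
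$\Gamma=C(\kappa)\sup|m|$ such that, if $\eps_0$ is small, every $\rho$-step from a
stopping time $u\ge u_j$ satisfies
\[
 \E[\Delta D|\F_u]\le\Gamma\rho\,\omega,\qquad\text{where }
 \omega=\min(\eps_0,r_u(i\rho))^{1/10}.
\]
Moreover, $\E[\Delta D|\F_u]=o(\rho)$ as $\rho\to\infty$, uniformly in $y$ and $u$.

\medskip
\textbf{Claim 2.} For every $t$, the variables $D_t$ and $\Xi_t$ are tight, uniformly
in $y$.

\medskip
\textbf{Claim 3.} For every $t$, the Hölder constant of $D$ on $[0,t]$ with exponent
$\frac12+\frac14\beta_1$ is tight, uniformly in $y$.

\medskip
\textbf{Proof of Claim 1.} The increment $\Delta D$ is at most $\sup|m|$ times the weight
of the contributing points captured during the step. We split these points according to
the size of $|Z_u|$.

Suppose that $|Z_u|\ge\rho$ and that $z$ is captured at time $s$, at the position
$w=x+iy$. Then $|w|\ge\rho/2$, and $w$ has modulus and imaginary part comparable to those
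of $Z_u$. Since $r_s(w)\le\min(\eps_0,\Upsilon_u)$, \eqref{eq:koebe} gives
$r_s(w)^p\le r_s(w)^{1/10}\le C\omega(|w|^2/\rho y)^{1/5}$. Put $l=\max(\rho,y)$. The total
weight of these points is at most
\[
 C\rho^2\omega\int_{|w|\ge\rho/2}\Bigl(\frac{|w|^2}{\rho y}\Bigr)^{1/5}
 \frac{y^\mu\,dx}{|w|^{2+\mu}}
 \le C\rho\,\omega\Bigl(\frac\rho l\Bigr)^{4/5}\Bigl(\frac yl\Bigr)^{\mu-1/5}
 \le C\rho\,\omega .
\]
If $\rho\le y$, no other points can be captured, and the bound of the claim follows.

Now assume this bound for all steps of size at most $2^ny$, and let $\rho\le2^{n+1}y$.
Freeze $\delta$ at the end of our step; this can only reduce the increments of $D$ in
other steps. Let $z$ be a contributing point with $|Z_u|<\rho$, and consider
\[
 N=M\bigl(1+(\Upsilon/\eps_0)^{1/10}(S^{-1/5}+C_0)\bigr).
\]
By \eqref{eq:T2}, this is a test process with
$\zeta\asymp\min(1,(\Upsilon/\eps_0)^{1/10}S^{-1/5})$, and its constants depend only on
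$\kappa$. By \eqref{eq:koebe}, $r_v(i|Z_v|)\le4\Upsilon_vS_v^{-2}$. Hence for each step of
$z$ with $|Z_v|<\rho/2$ the induction hypothesis gives
\[
 \E[\Delta D|\F_v]\le C\Gamma\eps_0^{1/10}\,\zeta_v|Z_v| .
\]
This is \eqref{eq:small} if $\eps_0$ is small. Lemma~\ref{lem:step} applies with
$\rho_0=\rho/2$ and $K=1/5$. On the event $\{\sigma_y>u\}$ it yields
$\E[M_{\sigma_y}|\F_u]\le CM_uS_u^{-1/5}$, with $C$ depending only on $\kappa$.

At the points under consideration $r_u^p\le C\omega(\rho/\varrho\sin\theta)^{1/5}$, by
\eqref{eq:koebe}. So by \eqref{eq:polar} their expected weight is at most
\[
 C\omega\int_0^\rho\!\!\int_0^\pi(\rho/\varrho)^{1/5}\sin^{\mu-7/5}\theta\,d\theta\,d\varrho
 \le C\rho\,\omega ,
\]
where we used $\mu>1/2$. This constant does not depend on $\Gamma$ or $n$, so the
induction closes.

Finally, let $\rho$ be large. The first of our two bounds is then $O(\rho^{6/5-\mu})$. In
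the second, the integration can be restricted to $\varrho\sin\theta\le C(R)$, which makes
it $o(\rho)$.

\medskip
\textbf{Proof of Claim 2.} By Claim 1, a $\rho$-step from $u_j$ is ended by $D$ with
probability $o(1)$ as $\rho\to\infty$. The probability that it is ended by one of the other
two conditions within time $t$ is also $o(1)$. There are at most $n_0$ periods, so $D_t$
is tight, and so is $\sup_{s\le t}|W_s|$.

The process $N^\circ$ of Lemma~\ref{lem:tip} has constant $\zeta$. If $\eps_0$ is small,
Claim 1 gives \eqref{eq:small} for all its steps. Applying Lemma~\ref{lem:step} with
$\rho_0=\infty$ in each period, we get $\E N^\circ_\sigma\le C^{n_0}N^\circ_0$. Now
Lemma~\ref{lem:tip} shows that $\Xi_t$ is tight.

\medskip
\textbf{Proof of Claim 3.} By Claim 2 we may stop when $t+|W_t|$ or $\Xi_t$ exceeds $K$.
Let $I$ be a dyadic interval of length $h^2$. We have $D(I)\le A^y[|m|](I)$. If $h\le y$,
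then $D(I)\le Ch^{1+\beta_1}$ by \eqref{eq:vbound}. If $h>y$, then \eqref{eq:levels} and
\eqref{eq:vbound} give
\[
 D(I)\le Ch^{1+\beta_1}+\sqrt\kappa\,\Bigl|\int_IH\,dB\Bigr|+Ch^{\beta_1}D(I),\qquad
 |H|\le Ch^{\beta_1}.
\]
For small $h$ the last term is absorbed into the left-hand side. The stochastic integral
exceeds $h^{1+\beta_1/2}$ in modulus with probability at most $2\exp(-ch^{-\beta_1})$.
These probabilities are summable over all dyadic intervals, and the claim follows.

\medskip
It remains to let $y\to0$. By Claims 2 and 3, the pairs $(B,W^{(y)})$ are tight. In any
limit $(B,W)$, the process $B$ is a Brownian motion in the joint filtration and $W$ is
admissible.

The cutoff $\psi$ affects only points with $\Upsilon\ge\eps_0/2$, whose weight at capture
is $O(y)$. Hence $W^{(y)}-\sqrt\kappa B=A^y[m]+O(y)$, the functional being evaluated at
$W^{(y)}$. By \eqref{eq:levels} and Claim 2, we may replace $A^y[m]$ here by $A^h[m]$ with
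an error which tends to $0$ in probability as $h\to0$, uniformly in $y<h$. For fixed $h$,
the functional $A^h[m]$ is continuous in the driving function. So by
Proposition~\ref{prop:A} the limit $W$ solves \eqref{eq:sde}.

In the same way, any limit of triples $(B,W^{(y)},W^{(y')})$ consists of two solutions
with a common $B$. They coincide by uniqueness. By the Gyöngy--Krylov criterion
\cite[Lemma 1.1]{GK}, $W^{(y)}$ converges in probability, and its limit is a solution
adapted to $B$.
\end{proof}

\subsection{Conformal covariance and the domain Markov property}
For a conformal map $\phi$ write $m_\phi=(m\circ\phi)\,|\phi'|^p$. Formula \eqref{eq:v}
shows that equation \eqref{eq:sde} depends on the pair $(F,m)$ only through the function
$m_F$ on $\HH$. Let $\mathcal M$ be the class of all functions $m_F$ with $F$ and $m$ as in
Theorem~\ref{th:main}. Each element of $\mathcal M$ thus determines a law of $W$, and hence
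a law of a curve in $\HH$.

Let $\Omega$ be a simply connected hyperbolic domain with two distinct prime ends $a,b$,
and let $\phi:\HH\to\Omega$ be a conformal map sending $0,\infty$ to $a,b$. Let $m$ be a
function on $\Omega$ with $m_\phi\in\mathcal M$; for instance, any compactly supported
Lipschitz function will do. We denote by $\PP_{\Omega,a,b,m}$ the image under $\phi$ of the
law determined by $m_\phi$, and call it \emph{massive $SLE_\kappa$}.

\begin{theorem}\label{th:markov}
The law $\PP_{\Omega,a,b,m}$ does not depend on $\phi$, up to a linear change of time, and
has the following properties.
\begin{enumerate}
\item For a conformal map $\chi$ onto $\Omega$,
$\PP_{\Omega,a,b,m}=\chi_*\PP_{\chi^{-1}\Omega,\,\chi^{-1}a,\,\chi^{-1}b,\,m_\chi}$.
\item Given the curve up to a finite stopping time $u$, its continuation has the law
$\PP_{\Omega_u,\gamma_u,b,m}$, where $\Omega_u$ is the remaining domain.
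\end{enumerate}
\end{theorem}

\begin{proof}
Let $c>0$. Replace $W_t$, $F(w)$ and $m(z)$ by $cW_{t/c^2}$, $cF(w/c)$ and $c^{-p}m(z/c)$.
By \eqref{eq:v}, the new $A^{cy}_t[m]$ equals $c$ times the old $A^y_{t/c^2}[m]$. So
solutions are mapped to solutions. This proves independence of $\phi$, and (1) follows.

The map $f_u$ is regular, and the chain with initial map $f_u$ driven by $W^u$ is
$(f_{u+t})_{t\ge0}$. Therefore, conditionally on $\F_u$, the process $W^u$ is an admissible
solution of \eqref{eq:sde} for the pair $(f_u,m)$. Theorem~\ref{th:main} identifies its
law, which proves (2).
\end{proof}

\section{Geometry of the curves}\label{sec:geometry}

In this section $F=\id$.

\subsection{Phases and dimensions}

\begin{theorem}\label{th:geometry}
Let $W$ be admissible, for instance a solution of \eqref{eq:sde}. Then almost surely:
\begin{enumerate}
\item $\gamma$ is simple if $\kappa\le4$, and has double points if $\kappa>4$;
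\item $\gamma[s,t]$ has Hausdorff dimension $d=1+\kappa/8$ for all $s<t$;
\item $A$ is strictly increasing, and $dA$ is carried by a set of Hausdorff dimension
$d_A$ and vanishes on all sets of smaller dimension, where $d_A$ is given by
\eqref{eq:dA}.
\end{enumerate}
\end{theorem}

For $\delta=0$, the first two statements are the theorems of \cite{RS} and \cite{Beffara}.

\begin{proof}
We may assume that $W\in\cA(\alpha,K)$.

\medskip
\emph{Phases.} Lemma~\ref{lem:step} applies equally to $X_t=g_t(x)-W_t$ with $x>0$. Let
$\kappa\le4$. Until the end of the first step at which $X>R$, the process
$N=3+\log(R/X)-(X/R)^k$ is a test process with $\zeta\ge cX^{2k}$. For $2k<2\alpha-1$ the
lemma bounds $\E N_\sigma$, so $X$ never reaches $0$. By symmetry, $\gamma$ avoids
$\R\setminus\{0\}$. Applying this to $W^u$ for rational $u$ shows that $\gamma$ is simple,
as in \cite[Theorem 6.1]{RS}.

Let $\kappa>4$ and $0<k<1-4/\kappa$. Then $X^k$ is a test process with constant $\zeta$, so
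$X$ reaches a level $h$ before $0$ with probability at most $C(x/h)^k$. If $X$ stays in
$(0,h)$ up to time $t$, then $W_t\ge2t/h-h$. Hence $T(x)\to0$ in probability as $x\to0$, and
$\gamma$ hits $(0,\infty)$ at arbitrarily small times. Applied to $W^u$, for a rational $u$
with $\gamma_u\in\HH$, this produces double points.

\medskip
\emph{Upper bound in {\rm(2)}.} Stop when $t+|W_t|$ or $\Xi_t$ exceeds a constant. For a
small $h$ and a time $t$, let $y$ be the smallest dyadic number with $r_t(iy)\ge h$. Then
$r_t(iy)\asymp h$. Summing $r_t$ over the smaller dyadic scales gives
$|\gamma_t-f_t(iy)|\le Ch\log(1/h)$.

By \eqref{eq:grid}, a nearby point $z$ of a grid of mesh $h/8$ has $\im z\ge ch$ and
$M_t^{\nu_0}\ge ch^{d-2}$. By \eqref{eq:amp}, a given $z$ does so at some time with
probability at most $C(h/\im z)^{2-d}$. The expected number of such grid points is thus
$O(h^{-d})$, and the bound follows.

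\medskip
\emph{Upper bound in {\rm(3)}.} Fix a nonzero $\varphi\ge0$ with compact support in $\HH$,
and a finite time interval. We use a sequence of levels tending to $0$ along which the
convergence in Proposition~\ref{prop:A} holds almost surely.

Let $z\in\operatorname{supp}\varphi$ be good at the time $t=\sigma_y$, with $\nu=\mu$, and
let $h>y$ be small. The interval $[\sigma_{2h},\sigma_h]$ has length at least $3h^2/4$. By
(G1) it lies in $[t-Ch^{2-2\eps},t]$. On this interval, the points $w$ with $\im w=h$ that
lie within distance $2h$ of $Z_s(z)$ give
\[
 v^h_s[1]\ge c\,h^{-1}\Upsilon_s^pS_s^{2+\mu}\ge c\,h^{pq-1+C\eps}.
\]
So $t$ belongs to the closed set
\[
 E_h=\{t:A^h_t-A^h_{(t-Ch^{2-2\eps})_+}\ge ch^{2d_A+C\eps}\}.
\]
Since $A^h$ stays bounded, $E_h$ is covered by $O(h^{-2d_A-C\eps})$ intervals of length
$h^{2-2\eps}$. The intersection $E$ of the sets $E_h$ over all small levels $h$ therefore
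has dimension at most $d_A+C\eps$.

Let $y\to0$ and apply the portmanteau theorem to finite intersections of the sets $E_h$.
We find that the expected $\varphi(\gamma)\,dA$-mass of the complement of $E$ is at most
the expected weight of the points which are not good. By Lemma~\ref{lem:good}, this tends
to $0$ as $L\to\infty$. Finally, let $\eps\to0$ and let $\varphi$ increase to $1$ on $\HH$.

\medskip
\emph{Lower bounds.} For $\nu\in\{\mu,\nu_0\}$ consider the random measure
\[
 n_y(dz)=\varphi(z)\,M^\nu_{\sigma_y}\one\{z\text{ is good at }\sigma_y\}\,dz .
\]
By Corollary~\ref{cor:moments} and Lemma~\ref{lem:good}, $c\le\E n_y(\HH)\le C$ if $L$ is
large. By (G1), all the points of this measure are captured before a nonrandom time $t_1$.

To estimate $n_y\otimes n_y$, order two points so that $u=\sigma_y(z)\le\sigma_y(z')$, and
condition on $\F_u$. By \eqref{eq:amp}, the weight of $z'$ may be replaced by
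$CM_u^\nu(z')\one\{z'\text{ is good at }u\}$. We then sum over the squares in (G2).

Let $\nu=\nu_0$ and $0\le s<d$. The image of a square at height $h$ has diameter comparable
to $\Upsilon$. Its contribution to $\int|z-z'|^{-s}M_u^{\nu_0}(z')\,dz'$ is therefore at
most $C\Upsilon^{d-s}\le Ch^{(q-\eps)(d-s)}$. For small $\eps$ the sum over all squares
converges, so
\begin{equation}\label{eq:energy1}
 \E\iint|z-z'|^{-s}\,n_y(dz)\,n_y(dz')\le C .
\end{equation}

Let $\nu=\mu$. A square at height $h$ contributes at most $Ch^{1+p(q-\eps)}$ to
$\int M_u\,dz'$, by \eqref{eq:polar}. If $z'$ is captured within time $l^2\ge y^2$ after
$u$, then $Y_u(z')\le3l$, since $dY^2/dt\ge-4$. So such points contribute at most
$Cl^{2d_A-C\eps}$. For $0\le s<d_A$ and small $\eps$ we obtain
\begin{equation}\label{eq:energy2}
 \E\iint\max\bigl(|\sigma_y(z)-\sigma_y(z')|,\,y^2\bigr)^{-s}\,n_y(dz)\,n_y(dz')\le C .
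\end{equation}
By \eqref{eq:energy2} and Fatou's lemma, a subsequential limit of the images of $n_y$ under
$\sigma_y$ is a measure of finite $s$-energy. It is dominated by $\varphi(\gamma)\,dA$, and
by Lemma~\ref{lem:good} the expected mass of the difference can be made arbitrarily small.
Hence $dA$ vanishes on sets of dimension less than $s$.

Taking $s=0$ in \eqref{eq:energy1} and \eqref{eq:energy2} bounds the second moment of
$n_y(\HH)$. By the Paley--Zygmund inequality, for each $\nu$ there is a nonzero
subsequential limit, of finite energy, with probability at least $c>0$. For $\nu=\mu$ this
means that $\int_0^{t_1}\varphi(\gamma)\,dA>0$. For $\nu=\nu_0$ the limit is supported on
$\gamma[0,t_1]\cap\operatorname{supp}\varphi$, since $\Upsilon\le Ly^{q-\eps}$ at capture.
This set then has dimension at least $s$, by Frostman's lemma.

Choose $c$ and $t_1$ for the class $\cA(\alpha,1)$. For small $l$, the process
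$l^{-1}W^u_{l^2t}$, with drift frozen at $t_1$, belongs to this class. The map $f_u$ is
bi-Lipschitz on compact subsets of $\HH$, and by \eqref{eq:v} it multiplies $dA$ by
$|f_u'|^p$. So, conditionally on $\F_u$, the process $A$ increases on $[u,u+l^2t_1]$ with
probability at least $c$. Likewise, the corresponding arc has dimension at least $s$ with
probability at least $c$. Divide an interval with rational ends into $n$ equal parts. Either
property fails on all the parts with probability at most $(1-c)^n$, and we let
$n\to\infty$.
\end{proof}

\subsection{Singularity}

\begin{theorem}\label{th:singular}
Let $0<\kappa<8$ and $t>0$. Let $\PP$ and $\tilde\PP$ be the laws on $[0,t]$ of the
solutions of \eqref{eq:sde} with masses $m$ and $\tilde m$. The restriction of $\PP$ to the
event that $m\ne\tilde m$ at some point of $\gamma[0,t]$ is singular with respect to
$\tilde\PP$. In particular, if $m(0)\ne0$, then massive $SLE_\kappa$ is singular with
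respect to $SLE_\kappa$ on every time interval $[0,t]$.
\end{theorem}

\begin{proof}
Work on the space of driving functions with the measure $\mathbb Q=(\PP+\tilde\PP)/2$.
The processes $\gamma$ and $A$ are defined $\mathbb Q$-almost surely, and $W$ is a
$\mathbb Q$-semimartingale \cite[Chapter II, Theorem 3]{Protter}. Its quadratic variation is
$\kappa s$ at time $s$. Let $V$ be its part of finite variation under $\mathbb Q$.

By Girsanov's theorem and the Kunita--Watanabe inequality, $\int m(\gamma)\,dA-V$ is
absolutely continuous in time, $\PP$-almost surely. The same is true of
$\int\tilde m(\gamma)\,dA-V$ under $\tilde\PP$. Hence $\int(m-\tilde m)(\gamma)\,dA$ is
absolutely continuous almost surely on the set where both densities $d\PP/d\mathbb Q$ and
$d\tilde\PP/d\mathbb Q$ are positive.

By Theorem~\ref{th:geometry}, $dA$ has full support and is singular with respect to
Lebesgue measure. So on this set $m=\tilde m$ along $\gamma[0,t]$.
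\end{proof}

\section{Uniqueness of the drift}\label{sec:rigidity}

Let $W=\sqrt\kappa B$ and $F=\id$, and denote by $\gamma^u$ the curve driven by $W^u$.
Conditions (2) and (3) below say that $m(\gamma)\,dA'$ transforms like the increment of a
driving function when $m$ is a density of weight $p'$. The process $A$ satisfies all the
conditions with $p'=p$, by \eqref{eq:v}, Proposition~\ref{prop:A}, \eqref{eq:amp} and
Theorem~\ref{th:geometry}.

\begin{theorem}\label{th:rigidity}
Let $A'=A'(W)$ be a continuous nondecreasing adapted process with $A'_0=0$, which does not
charge $\{t:\gamma_t\in\R\}$. Suppose that for some $p'\in\R$:
\begin{enumerate}
\item the measure $I(\varphi)=\E\int_0^\infty\varphi(\gamma)\,dA'$ on $\HH$ is locally
finite and nonzero;
\item $A'_t(cW_{\cdot/c^2})=c^{1+p'}A'_{t/c^2}(W)$ almost surely, for each $c>0$;
\item for each finite stopping time $u$ and each Borel $\varphi\ge0$,
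\[
 \int_u^\infty\varphi(\gamma)\,dA'(W)=\int_0^\infty\varphi_u(\gamma^u)\,dA'(W^u)
\]
almost surely, where $\varphi_u=(\varphi\circ f_u)|f_u'|^{p'}$ on $\HH$ and $\varphi_u=0$
on $\R$.
\end{enumerate}
Then $p'=p$, and $A'$ is a constant multiple of $A$.
\end{theorem}

\begin{proof}
By (3), the process $\int_0^t\varphi(\gamma)\,dA'+I(\varphi_t)$ is a martingale for every
smooth $\varphi$ with compact support in $\HH$. The first term vanishes for small $t$. By
Itô's formula, $I$ is therefore a distributional solution of a second order equation. For a
density $G$, this equation says that $N=|g_t'|^{2-p'}G(Z_t)$ is a local martingale.

By (2), $I$ is homogeneous of degree $1+p'$, so the equation is an ordinary one in the
angle $\theta$. Hence $I$ has a smooth density, and $N=\Upsilon^{p'-p}h(\arg Z)\,M$, where
\begin{equation}\label{eq:jacobi}
 \frac\kappa2h''+\kappa n\cot\theta\;h'=4(p'-p)\,h,\qquad n=1+\mu-\frac4\kappa>1 .
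\end{equation}
Since $h$ is nonnegative and nonzero, it is positive.

Weight the law of $W$ by $M(z)$, and use the time $s$ for which
$\Upsilon=\Upsilon_0e^{-4s}$. Then $\theta_s=\arg Z$ is the diffusion whose generator is the
left-hand side of \eqref{eq:jacobi}. It is recurrent on $(0,\pi)$, with invariant density
proportional to $\sin^{2n}\theta$. The process $e^{-4(p'-p)s}h(\theta_s)$ is a positive
local martingale, so it converges. This excludes $p'<p$, and for $p'=p$ it forces $h$ to be
constant.

Suppose that $p'>p$. The exponents of \eqref{eq:jacobi} at the endpoints are $0$ and
$1-2n$, so $h$ is integrable with respect to the invariant law. For $s\ge1$ the transition
density with respect to this law is uniformly bounded, by its expansion in Gegenbauer
polynomials. So the weighted expectation of $h(\theta_s)$ is bounded for $s\ge1$.

Let $U$ be the disk of radius $\eps$ about $i$, and let $\tau$ be the time at which
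$\gamma$ comes within $2\eps$ of $i$. By (3), $I(U)=\E\int_UN_\tau(z)\,dz$. If $z\in U$ and
$\tau<T(z)$, then $\Upsilon_\tau(z)\le6\eps$. Since $N$ is a supermartingale, $\E N_\tau(z)$
is at most the expectation of $N$ at the time when $\Upsilon=6\eps$. By the previous
paragraph this is $O(\eps^{p'-p})$. Thus $I(U)=o(\eps^2)$, which contradicts the positivity
of $h$.

Hence $p'=p$ and $I(\varphi_t)=c\int\varphi M_t\,dz$ for a constant $c$. Letting $y\to0$ in
\eqref{eq:identity} shows that $\int_0^t\varphi(\gamma)\,dA+\int\varphi M_t\,dz$ is a local
martingale. Therefore $\int_0^t\varphi(\gamma)\,d(A'-cA)$ is a continuous local martingale
of finite variation, and it vanishes.
\end{proof}

\end{document}
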